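\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\sn}{\mathsf n}\newcommand{\sr}{\mathsf r}\newcommand{\se}{\mathsf e}
\newcommand{\sR}{\mathsf R}\newcommand{\sfc}{\mathsf c}
\newcommand{\eps}{\varepsilon}\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\osc}{osc}
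\newcommand{\step}[2]{\medskip\noindent\emph{Step #1 (#2).}}

\title{Second Order Asymptotics for the\\ Random Euclidean Assignment Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the second order behavior of the minimal total length of a matching between two independent samples of $n$ uniform points on a flat torus of dimension $d\ge3$. The expectation has the finite size correction conjectured by Caracciolo, Lucibello, Parisi and Sicuro. For $d=3$ the variance is asymptotic to a constant times $n^{2/3}$ and the limit law is not Gaussian. For $d=4$ the variance is asymptotic to a constant times $n^{1/2}\log n$ and the limit law is Gaussian. The results extend to the concave costs $|x-y|^p$, with $p>1/2$ if $d=3$; below this threshold the fluctuations are of smaller order.

The main step is to show that every moment of the edge length has the order of the distance between neighboring points. In place of a regularity theory, which these costs lack, we use an integration by parts along translations of the sample. It needs only a lower bound on the ellipticity of the linearized problem.
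\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points on a flat torus $\R^d/\Lambda$ of unit volume. For $p>0$, the cost of the random Euclidean assignment problem is
\[
 M_n=\min_{\pi\in\mathcal S_n}\sum_{i=1}^n\dist(X_i,Y_{\pi(i)})^p .
\]
The original problem is the case $p=1$, where $M_n$ is the length of the shortest matching and $M_n/n$ is the Kantorovich distance between the two empirical measures.

The leading order is well understood. In the plane it carries a logarithm \cite{AKT}, with exact constants obtained in \cite{AST,AGGT}. For $d\ge3$ one has $\EE M_n\sim\sfc\,n^{1-p/d}$, see \cite{Ta,BB,GT}. Huesmann, Goldman and Trevisan \cite{HGT} proved, for quadratic transport to the uniform measure, that the constant does not depend on the boundary conditions; see \cite{HW,Xu} for extensions. They also asked for quantitative results, in the spirit of stochastic homogenization, and pointed to the rate predicted by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS}.

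The prediction is that, for $d\ge3$ and every $p>0$, the large scales contribute to $M_n$ through a Coulomb energy. If $\widehat{\delta\rho}_k$ are the Fourier coefficients of the difference of the empirical measures, this energy is a multiple of
\begin{equation}\label{ansatz}
 \sum_{k\neq0}\frac{|\widehat{\delta\rho}_k|^2}{4\pi^2|k|^2}.
\end{equation}
After regularization, \eqref{ansatz} leads to the conjecture
\begin{equation}\label{clps}
 n^{p/d-1}\,\EE M_n=\sfc+\alpha\, n^{-(d-2)/d}+o\big(n^{-(d-2)/d}\big),
\end{equation}
which is supported in \cite{CLPS} by simulations for $p=1,2,3,4$.

Recent progress beyond the leading order concerns strictly convex costs. For $p=2$, Xu \cite{Xu} identified the constant term of the expectation in the plane. Feng and Mordant \cite{FM} and Feng \cite{Fe} obtained limit laws for the quadratic cost between one sample and the uniform measure. Goldman, Koch and Trevisan \cite{GKT} bounded the moments of the edge lengths up to logarithmic factors, by comparison with equations of $p$-Laplacian type; see also \cite{DMT} for concentration estimates. For $p\le1$ there is no such limit equation, and one long edge does not force the nearby edges to be long. As far as we know, \eqref{clps} was open for every $p\le1$, and so was the order of the variance for $d=3,4$.

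\subsection{Main result}

Throughout the paper we assume
\begin{equation}\label{range}
 d\ge3,\qquad \gamma:=(2-d/2)_+<p\le1 .
\end{equation}
This includes $p=1$ in every dimension $d\ge3$. Let $G_\Lambda$ be the Green function of $-\Delta$ on $\R^d/\Lambda$ with zero mean, let $G_0$ be that of $\R^d$, and let
\[
 \sR(\Lambda)=\lim_{x\to0}\big(G_\Lambda(x)-G_0(x)\big)
\]
be the Robin constant. One has $\sR(\Z^d)=\zeta_d(1)/(4\pi^2)$, where $\zeta_d(s)$ is the analytic continuation of $\sum_{k\ne0}|k|^{-2s}$. We write $\Lambda^*$ for the dual lattice.

\begin{theorem}\label{main}
Assume \eqref{range}. There are constants $\sfc,\kappa\in(0,\infty)$, depending only on $p$ and $d$, such that the following holds on every flat torus $\R^d/\Lambda$ of unit volume.
\begin{enumerate}
\item[(i)] As $n\to\infty$,
\[
 \EE M_n=\sfc\,n^{1-p/d}+\kappa\,\sR(\Lambda)\,n^{(2-p)/d}+o\big(n^{(2-p)/d}\big).
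\]
\item[(ii)] If $d=3$, then $\Var M_n\sim\frac{\kappa^2}{8\pi^4}\big(\sum_{k\in\Lambda^*\setminus\{0\}}|k|^{-4}\big)\,n^{(4-2p)/3}$ and
\[
 \frac{M_n-\EE M_n}{n^{(2-p)/3}}\ \longrightarrow\ \kappa\sum_{k\in\Lambda^*\setminus\{0\}}\frac{\mathsf E_k-1}{4\pi^2|k|^2}\qquad\text{in law},
\]
where the $\mathsf E_k=\mathsf E_{-k}$ are otherwise independent standard exponential variables.
\item[(iii)] If $d=4$, then $\Var M_n\sim\frac{\kappa^2}{16\pi^2}\,n^{1-p/2}\log n$, and $(M_n-\EE M_n)/\sqrt{\Var M_n}$ converges in law to a standard Gaussian.
\end{enumerate}
\end{theorem}

Thus the shortest matching in dimension three fluctuates on the scale $n^{1/3}$, whereas a sum of $n$ independent edge lengths would fluctuate on the scale $n^{1/6}$. The constant $\kappa$ is the effective resistivity of a stationary network. For $p=1$ and $d=3$, the numerical value $\alpha\approx-0.233$ in \cite{CLPS} corresponds to $\kappa\approx1.03$.

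\begin{remark}\label{threshold}
The Efron--Stein inequality gives $\Var M_n\le Cn$ for every $p$. If $d=3$ and $p<1/2$, then $n\ll n^{(4-2p)/3}$. Hence (ii) is false in that range, and the ansatz \eqref{ansatz} does not describe the fluctuations for all $p>0$. The threshold in \eqref{range} is therefore sharp for (ii), up to the endpoint.
\end{remark}

The proof rests on the following estimate.

\begin{theorem}\label{edges}
Assume \eqref{range} and let $\pi$ be the optimal permutation. For every $q<\infty$,
\[
 \EE\Big[\frac1n\sum_{i=1}^n\dist(X_i,Y_{\pi(i)})^q\Big]\le C(p,q,\Lambda)\, n^{-q/d}.
\]
\end{theorem}

\subsection{Comments on the proof technique}

We rescale to unit density, on a torus of size $L=n^{1/d}$. By an identity of Xu \cite{Xu}, the Kantorovich potential $u$ of the matching has the law of the potential of a semi-discrete problem with exponential masses. The derivative of $u$ with respect to one mass is the Green function $G$ of an electrical network on the cells \cite{KMT}. This network was used to study fluctuations for $p=2$ in \cite{Fe}.

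\subsubsection*{Long edges}
For $p\le1$ the network is elliptic from below whatever the edge lengths are. An upper bound needs short edges. An edge of length $t$ forces an increment $t^p$ of $u$, while \eqref{ansatz} suggests increments of order $t^\gamma$. This explains \eqref{range}.

To bound $X=u(h)-u(0)$ one would normally combine a concentration inequality with the decay of $G(h,\cdot)-G(0,\cdot)$, as in \cite{GO}. But regularity of $G$ in its first variable is not available without upper ellipticity. For $d=3$ this approach only yields $|X|\les L^{1/2}$.

We use instead that $X$ is the change of $u(0)$ when the whole sample is translated, and that translations preserve the law. For a Gaussian noise with Malliavin derivative $D_z$, one would have
\[
 \EE\big[\phi\ \partial_eu(x)\big]=\EE\int D_z\phi\ \,\partial_e^{z}D_zu(x)\,dz .
\]
Take $\phi=X^{q-1}$. The derivative now acts on the second variable of $D_zu(x)=-G(x,z)$, and half of it can be moved to the other factor. Only the $\dot H^{1/2}$ norm of $G(x,\cdot)$ appears. In dimension three its square is at most logarithmic in $L$, by lower ellipticity alone. This suggests $|X|\les|h|^{1/2}$ up to logarithms. Proposition~\ref{osc} is a rigorous version for point clouds. The dependence on $L$ is then removed by gluing potentials on subcubes and using the concavity of the dual problem, an idea taken from \cite{HGT}.

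\subsubsection*{From short edges to the Coulomb energy}
Once the edges are short, Moser's iteration and homogenization show that $G$ is asymptotic to $\kappa G_\Lambda$. For the expectation we compare a torus with a double cover, replacing pairs of periodic copies by independent points. Each replacement is measured by one value of $G$. A related comparison of periodized ensembles appears in \cite{CJOX}. For the fluctuations we show that the Coulomb energy exhausts the Efron--Stein bound.

\subsection{Further questions and conjectures}
\begin{enumerate}
\item[i)] For $d=3$ and $p<1/2$ we expect long edges at all scales, and a correction in \eqref{clps} of relative order $n^{p/3-1/2}$. We prove nothing in this range beyond Remark~\ref{threshold}.
\item[ii)] On the cube, (ii) should hold with the Neumann eigenvalues. Our proof of Proposition~\ref{osc} needs exact translation invariance.
\item[iii)] The error in Theorem~\ref{main}(i) is qualitative. It would be interesting to make it algebraic, and to find the true tail of the edge lengths.
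\end{enumerate}

\subsection{Structure of the paper}
Section~\ref{sec2} introduces the network and the semi-discrete representation. Section~\ref{sec3} contains the deterministic estimates. Section~\ref{sec4} proves Theorem~\ref{edges} and then Theorem~\ref{main}.

\section{Notation and basic facts}\label{sec2}

From now on $\T=\R^d/\Lambda$ has volume $V=L^d$, where $L$ is large and $L^{-1}\Lambda$ lies in a fixed compact set of lattices. Objects on $\T$ are identified with periodic objects on $\R^d$. We write $A\les B$ if $A\le CB$. Constants may depend on $d$, $p$, the compact set and exponents that are being held fixed, but never on $L$. We fix a smooth radial probability density $\rho$ supported in $B_1$ and set $\rho_r=r^{-d}\rho(\cdot/r)$. A function $\phi$ is a \emph{competitor} if $|\phi(x)-\phi(y)|\le|x-y|^p$ for all $x,y$.

\subsection{Semi-discrete transport}

Consider a periodic set of distinct \emph{sites} $y_i$, with $O(V)$ sites per period, and periodic weights $v_i$. Put $h_i=|\cdot-y_i|^p$ and
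\[
 u=\min_i(v_i+h_i),\qquad C_i=\{u=v_i+h_i\},\qquad m_i=|C_i|,\qquad \Gamma_{ij}=C_i\cap C_j .
\]
The cells $C_i$ overlap in null sets, and we set $T(x)=y_i$ on $C_i$. All the $m_i$ are positive exactly when $|v_i-v_j|<|y_i-y_j|^p$ for all $i\neq j$. We then call the weights \emph{strict}. The function $u$ is a competitor, and $u(y_i)=v_i$ for strict weights.

Let $\mu=\sum_is_i\delta_{y_i}$ have total mass $S$ on $\T$. By Kantorovich duality, the cost of transporting $\frac SV\,dx$ to $\mu$ is
\[
 F(\mu)=\max_{\phi\text{ competitor}}\langle\phi\rangle_\mu,\qquad \langle\phi\rangle_\mu=\frac SV\int_\T\phi\,dx-\int_\T\phi\,d\mu .
\]
The maximum is attained by a function $u$ as above with $m_i=Vs_i/S$. We call it the \emph{potential} of $\mu$ and normalize it by $\int_\T u=0$. Note that $F(\mu)\les L^pS$.

We identify a family $(w_i)$ with the function equal to $w_i$ on $C_i$, and write $Dw$ for its distributional gradient. For strict weights, define
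\[
 c_{ij}=\int_{\Gamma_{ij}}\frac{d\cH^{d-1}}{|\nabla h_i-\nabla h_j|},\qquad (\cL w)_i=\sum_jc_{ij}(w_i-w_j),\qquad
 \mathfrak m_w=\sum_{\{i,j\}}\frac{(w_i-w_j)^2}{|\nabla h_i-\nabla h_j|}\,\cH^{d-1}\llcorner\Gamma_{ij}.
\]
The energy density is $\se(w)=\rho*\mathfrak m_w$. The energy is $\cE(w)=\int\se(w)$, the integral being over $\T$ for periodic $w$ and over $\R^d$ for finitely supported $w$.

Let $G(\cdot,j)$ be the periodic solution of $(\cL G(\cdot,j))_i=\delta_{ij}-m_i/V$ with zero integral. It is symmetric in $i,j$. We put $\cG f=\int_\T G(\cdot,x)f(x)\,dx$, so that $\cE(\cG f,w)=\int_\T(f-\fint_\T f)w$.

\begin{lemma}\label{hessian}
On the set of strict weights, the measures $|\nabla h_i-\nabla h_j|^{-1}\cH^{d-1}\llcorner\Gamma_{ij}$ depend continuously on $v$ for weak convergence, and $dm=-\cL\,dv$. If $C_i$ and $C_j$ lie within distance $r$ of their sites, then
\begin{equation}\label{upper}
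 c_{ij}\les r^{d+1-p}/|y_i-y_j| .
\end{equation}
The cost $F$ is $C^2$ in the positive masses, and
\begin{equation}\label{derivs}
 \frac{\partial^2F}{\partial s_i\partial s_j}=\frac VS\,G(i,j),\qquad \frac{\partial}{\partial s_j}\,\rho*u(x)=-\frac VS\big(\cG\rho(\cdot-x)\big)_j .
\end{equation}
\end{lemma}

\begin{proof}
This is the usual computation \cite{KMT}; we check that the singularities of the cost do no harm. By strictness $\Gamma_{ij}$ contains no site. Moreover $\nabla h_i\ne\nabla h_j$ on $\Gamma_{ij}$. For $p<1$ this holds because $z\mapsto|z|^{p-2}z$ is injective, and for $p=1$ because equality would force $|h_i-h_j|=|y_i-y_j|$. So $\Gamma_{ij}$ is a compact part of a smooth level surface.

The points $x$ lying in three cells form an $\cH^{d-1}$-null set. Indeed, where the three gradients are not collinear, they lie on a manifold of codimension two. Suppose the gradients are collinear. If the sites are not, then $x$ lies in their plane. This plane contains $\nabla h_i-\nabla h_j$, so it cuts the level surface along a curve. If the sites are collinear, then $x$ lies on their line. Otherwise the gradients would be three points of a strictly convex arc, with polar equation $r=c\cos^{1-p}\theta$.

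Continuity now follows by dominated convergence, and $dm=-\cL\,dv$ by the coarea formula. In the coordinates $r_1=|x-y_i|$, $r_2=|x-y_j|$, the volume element is a constant times $r_1r_2\,\delta^{d-3}|y_i-y_j|^{-1}dr_1dr_2$, where $\delta$ is the distance to the axis. Integrating along a level curve of $r_1^p-r_2^p$ gives \eqref{upper}.

If $\cE(w)=0$ then $Dw=0$, so $\cL$ is invertible modulo constants. The inverse function theorem and $\partial m_i/\partial s_j=\frac VS(\delta_{ij}-m_i/V)$ give $\partial v_i/\partial s_j=-\frac VSG(i,j)$. Since $\partial F/\partial s_i=-v_i$, we obtain \eqref{derivs}.
\end{proof}

\subsection{The bipartite problem}

Let $V=n$ and let $M$ be the assignment cost on $\T$, so that $M=L^pM_n$. Write $M(x)$ for its value when $X_n=x$, and put $U=M(\cdot)-\fint_\T M(\cdot)$. The next lemma and its counting argument are due to Xu \cite[Section 2]{Xu}. We include a short proof.

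\begin{lemma}\label{xu}
Let $\mu=\sum_{j\le n}a_j\delta_{Y_j}$, with independent standard exponential $a_j$, and let $u$ be its potential. Given $Y$, the function $U$ has the law of $u$, and $X_n$ is matched to the site of the cell of $U$ containing it. Moreover $\EE[M\mid Y]=\EE[F(\mu)\mid Y]$.
\end{lemma}

\begin{proof}
For a set $I$ of $n-1$ sources, let $v_j(I)$ be the least cost of matching $I$ to the $Y_l$ with $l\ne j$. For $I=\{X_1,\dots,X_{n-1}\}$ we have $M(x)=\min_j(v_j(I)+\dist(x,Y_j)^p)$. It suffices to show that the vector $(m_j/n)_j$ of these cells is uniform on the simplex. The last assertion then follows by exchangeability of the $X_i$, since $F(\mu)/S$ is independent of $S$.

Transport a unit mass from each point of $I$ optimally to demands $(n-1)/n$ at the $Y_j$, and let $\tilde v$ be dual weights. Every nonempty $A\subset I$ meets at least $n|A|/(n-1)>|A|$ cells of $\tilde v$. By Hall's marriage theorem, for each $j$ the points of $I$ can be matched to distinct cells that contain them, avoiding cell $j$. This matching is optimal, so $v(I)-\tilde v$ is constant.

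Now take $n-1+K$ independent sources. For each subset $I$ of size $n-1$, let $k_j(I)$ count the other sources in the $j$-th cell of $v(I)$. Extend the above plan by sending these sources to their cells. The result is optimal for the demands $k_j(I)+(n-1)/n$. The optimal plan is almost surely unique, because differences of costs have no atoms. The sources it splits are exactly those of $I$. Hence $I\mapsto k(I)$ is injective. By counting, it is a bijection onto the vectors of $n$ nonnegative integers with sum $K$. By exchangeability $k(I)$ is uniform on these vectors for each fixed $I$. As $K$ is arbitrary, $(m_j/n)_j$ has the moments of the uniform law.
\end{proof}

\section{Deterministic results}\label{sec3}

All weights in this section are strict.

\subsection{Ellipticity from below}

Let $\sn(z)$ be one plus the number of sites in $B_5(z)$, and let $\sn_*=\sup_z\sn(z)$. The next estimate does not involve the size of the cells.

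\begin{lemma}\label{poincare}
For every $w$ and $z$,
\begin{equation}\label{P}
 (\rho*|Dw|)^2\les\sn\,\se(w),\qquad \int_{B_1(z)}|w-\rho*w|^2\les\sn(z)\int_{B_3(z)}\se(w).
\end{equation}
\end{lemma}

\begin{proof}
Let $J=\sum_{\{i,j\}}|\nabla h_i-\nabla h_j|\,\cH^{d-1}\llcorner\Gamma_{ij}$. In the sense of distributions,
\[
 \Delta u=p(p+d-2)|x-T(x)|^{p-2}-J .
\]
On $B_2(z)$ we have $|x-T(x)|^{p-2}\le1+\sum_{y_i\in B_5(z)}|x-y_i|^{p-2}$. Since $u$ is a competitor, $|\rho_s*\Delta u|\les s^{p-2}$. Thus $\rho_s*J\les\sn(z)s^{p-2}$ on $B_1(z)$ for $s\le1$. By Cauchy--Schwarz,
\[
 (\rho_s*|Dw|)^2\les\sn(z)\,s^{p-2}\,\rho_s*\mathfrak m_w\qquad\text{on }B_1(z).
\]
The case $s=1$ is the first claim. The second follows from $|w-\rho*w|\le\int_0^1\rho_s*|Dw|\,ds$ and Minkowski's inequality.
\end{proof}

Let $w$ be periodic with zero mean and let $2^*=2d/(d-2)$. From \eqref{P} and the Sobolev inequality,
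\begin{equation}\label{S}
 \|w-\rho*w\|_2^2+\|\rho*w\|_{2^*}^2+(1+|e|)^{-2}\|w(\cdot+e)-w\|_2^2\les\sn_*\cE(w)\qquad(e\in\R^d).
\end{equation}
Summing the Poincar\'e inequality in $BV$ over dyadic radii between $R$ and $L$ gives, for $1\le R\les L$,
\begin{equation}\label{anchored}
 \fint_{B_R(z)}|w|\les R^{1-d/2}\Big(\sup_{R'\ge R}\fint_{B_{R'}(z)}\sn\Big)^{1/2}\cE(w)^{1/2}.
\end{equation}

\begin{lemma}\label{green}
We have $|G(i,j)|\les\sn_*(1+m_i^{-1/2})(1+m_j^{-1/2})$. If $w=\cG\rho(\cdot-x)$, then $\cE(w)\les\sn_*$, $|w_i|\les\sn_*(1+m_i^{-1/2})$, and
\begin{equation}\label{besov}
 \|w(\cdot+e)-w\|_2^2\les\sn_*^C\,r^{2\gamma}\log r\qquad\text{for }|e|\le r,\ r\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{S}, every $\phi$ with zero mean satisfies $\|\phi\|_{L^2(A)}\les(1+|A|^{1/d})(\sn_*\cE(\phi))^{1/2}$ for $A\subset\T$. The first three claims follow by duality.

For \eqref{besov} we use Stampacchia's truncations \cite{St}. Subtract from $w$ a median, which is $O(\sn_*)$, and let $w^t$ be the truncation of the result at $\pm t$. Then
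\begin{equation}\label{trunc}
 \cE(w^t)\le\cE(w,w^t)\le2t .
\end{equation}
As $w^t$ has median zero, \eqref{S} and Chebyshev's inequality give $|\{|w|\ge t\}|\les\sn_*^3t^{-d/(d-2)}$ for $t\le1$. Together with the bound in $L^2(A)$ for $A=\{|w|\ge1\}$, this yields
\[
 \|w-w^t\|_2^2\les\sn_*^C\Big(1+\int_t^1s^{1-d/(d-2)}\,ds\Big).
\]
By \eqref{S} and \eqref{trunc}, $\|w^t(\cdot+e)-w^t\|_2^2\les\sn_*r^2t$. Choose $t=r^{2-d}$.
\end{proof}

\subsection{Stability of the potential}

The following inequality plays the role that the results of Delalande and M\'erigot \cite{DM} have in \cite{HGT}.

\begin{lemma}\label{stability}
Let $u$ be the potential of $\mu$, let $\tilde u$ be a periodic competitor, and put $\psi=u-\tilde u$ and $g=(F(\mu)-\langle\tilde u\rangle_\mu)/S$. Then, for every $h\in\R^d$,
\[
 \fint_\T|\psi(\cdot+h)-\psi|\les|h|\,g^{1/2}+g .
\]
\end{lemma}

\begin{proof}
Let $w_i=\tilde u(y_i)-v_i$. The weights $v^t=v+tw$ are strict for $0\le t<1$. Let $u^t$ and $\cE_t$ be the associated function and energy. With $m_i$ the volumes at $t=0$, put $\Phi(t)=\int_\T u^t-\sum_im_iv^t_i$. Then $\Phi'(0)=0$ and $\Phi''(t)=-\cE_t(w)$. Since $u^t\ge(1-t)u+t\tilde u$, we have $\Phi(0)-tVg\le\Phi(t)\le\Phi(0)$. It follows that
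\[
 \int_0^{1/2}\cE_t(w)\,dt\les Vg,\qquad \int_\T\Big|u^{1/2}-\frac{u+\tilde u}2\Big|\le\frac{Vg}2 .
\]
The function $\partial_tu^t$ equals $w_i$ on the $i$-th cell at time $t$. By \eqref{P} and $\int_\T\sn\les V$, we get $|D(u^{1/2}-u)|(\T)\les Vg^{1/2}$. The claim follows.
\end{proof}

\subsection{Local boundedness}

Fix a large constant $r_0$. Let $\sr(z)$ be the least integer $r\in[r_0,L^{1/4}]$ with the following properties, and put $\sr(z)=L$ if there is none.
\begin{enumerate}
\item[(a)] If $C_i$ meets $B_{r^3}(z)$, then $C_i\subset B_r(y_i)$.
\item[(b)] The ball $B_{r^3}(z)$ contains at most $r^{4d}$ sites, and at most $r$ of them have $m_i<r^{-4d}$.
\end{enumerate}
Recall that $y_i\in C_i$. By \eqref{upper},
\begin{equation}\label{U}
 \sn(z)+\sum_{\Gamma_{ij}\cap B_1(z)\ne\emptyset}c_{ij}|y_i-y_j|^2\les\sr(z)^C .
\end{equation}
We adapt Moser's iteration under moment conditions (compare \cite{ADS}). Very small cells need a separate argument.

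\begin{proposition}\label{moser}
There are $\eps_0>0$ and $q_0,C<\infty$ such that the following holds. Let $R\les L$ and $f\ge0$. Suppose that $\sr\le R^{\eps_0}$ on $B_{4R}(z)$ and that $(\cL w)_i\le fm_i$ for $y_i\in B_{3R}(z)$. Then, with $N=(\fint_{B_{4R}(z)}\sr^{q_0})^{1/q_0}$,
\[
 \max_{y_i\in B_R(z)}w_i\les N^C\Big(\fint_{B_{3R}(z)}w_++fR^2\Big).
\]
\end{proposition}

\begin{proof}
Let $z=0$ and $\omega=w_++fR^2$. Then $\cL\omega\le fm$. By convexity, $\cL(\omega^\beta)\le\beta R^{-2}m\,\omega^\beta$ for $\beta\ge1$. Let $\omega^*(x)$ be the maximum of $\omega$ over the cells meeting $B_1(x)$.

\step1{Small cells} Fix $x\in B_{5R/2}$, put $r=\sr(x)$, and start from a cell that realizes $\omega^*(x)$. We add adjacent cells one at a time. Suppose that the union $A$ obtained so far consists of cells of volume less than $r^{-4d}$. There are at most $r$ of them, so $\rho*1_A\le1/2$, and \eqref{P} gives $\cE(1_A)\ge r^{-C}|A|$. Summing $\cL\omega\le fm$ over $A$, we find adjacent cells $i$ in $A$ and $j$ outside $A$ with $\omega_j\ge\omega_i-r^Cf$. We add $j$.

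After at most $r$ steps we reach a cell $C_j\subset B_{r^3}(x)$ with $m_j\ge r^{-4d}$ and $\omega^*(x)\le\omega_j+r^Cf$. For small $\eps_0$ the right-hand side is at most $(1+1/R)\omega_j$. Hence
\begin{equation}\label{star}
 \omega^*(x)^\beta\les\sr(x)^{4d}\int_{B_{\sr(x)^3}(x)}\omega^\beta\qquad(1\le\beta\le R).
\end{equation}

\step2{Iteration} Choose $s<2<t_1<t_2<s^*=ds/(d-s)$. We write $\|\cdot\|_{t,R'}$ for the norm in $L^t(B_{R'},R^{-d}dx)$. Let $R\le R'\le9R/4$ and $R^{-1/2}\le\delta\le1/4$. Take a cut-off $\eta$ equal to $1$ on $B_{R'+\delta R/3}$ and to $0$ outside $B_{R'+2\delta R/3}$, with $|\nabla\eta|\les1/(\delta R)$. With $\eta_i=\eta(y_i)$ and $\psi=\omega^\beta$, \eqref{U} gives
\[
 \cE(\eta\psi)=\sum_i\eta_i^2\psi_i(\cL\psi)_i+\sum_{\{i,j\}}c_{ij}\psi_i\psi_j(\eta_i-\eta_j)^2\les\frac{\beta}{\delta^2R^2}\int_{B_{R'+\delta R}}\sr^C(\omega^*)^{2\beta}.
\]
By \eqref{P} and the inequalities of H\"older and Sobolev, $\|\rho*(\eta\psi)\|_{s^*,3R}\les N^CR^{1-d/2}\cE(\eta\psi)^{1/2}$. On $B_{R'}$, \eqref{star} bounds $(\omega^*)^\beta$ by $\sr^C$ times the Hardy--Littlewood maximal function of $\rho*(\eta\psi)$. Using H\"older's inequality twice more, with $q_0$ large, we obtain
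\[
 \|\omega^*\|_{\beta t_2,R'}\le(CN\beta/\delta)^{C/\beta}\,\|\omega^*\|_{\beta t_1,R'+\delta R}.
\]
Now let $R'\le2R$ and $(\log R)^{-3}\le\delta\le1/4$. We iterate with $\beta=(t_2/t_1)^k$ and with $2^{-k-2}\delta$ in place of $\delta$, until $\beta\ge\log R$. At that point the norm controls the maximum, because $\omega^*\ge\omega_i$ on a unit ball around any point of $C_i$. By \eqref{star} with $\beta=1$, we can also bound the initial norm of $\omega^*$ by a norm of $\omega$. Thus
\[
 \sup_{B_{R'}}\omega\le(CN/\delta)^C\|\omega\|_{t_2,R'+\delta R}\le\frac12\sup_{B_{R'+\delta R}}\omega+(CN/\delta)^{C'}\fint_{B_{3R}}\omega .
\]
Apply this with $\delta=1/(4k^2)$ for $k=1,\dots,\lceil C\log R\rceil$. The remaining term is harmless, since \eqref{star} gives $\sup_{B_{2R}}\omega\le R^{C}\fint_{B_{3R}}\omega$.
\end{proof}

\section{Application to the random assignment problem}\label{sec4}

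Fix an element $\theta\in\T$ of order two. An \emph{object} is either a single atom $a\delta_Y$ or a pair $a(\delta_Y+\delta_{Y+\theta})$, where $Y$ is uniform and $a$ is an independent standard exponential variable. A \emph{standard} measure $\nu$ is a sum of independent objects, $N_1$ single atoms and $N_2$ pairs, with $|N_1+2N_2-V|\le V/L$.

An \emph{admissible} measure is $\mu=\nu+s\delta_z+t\delta_{z'}$. Here $\nu$ is standard, $z$ is uniform, and $z'$ is either $z+\theta$ or an independent uniform point. The masses $s,t\ge0$ have tails bounded by $e^{-x}$, and $\nu$, $(z,z')$, $(s,t)$ are independent. Admissible measures have translation invariant laws. All estimates below are uniform over them. Pairs and extra atoms are need only for Theorem~\ref{main}(i).

An event holds \emph{with overwhelming probability} if its complement has probability $O(L^{-K})$ for every $K$. We write $A\prec B$ if, for every $\eps>0$, we have $A\le L^\eps B$ with overwhelming probability. For instance $\sn_*\prec1$ and $|S/V-1|\les1/L$ with overwhelming probability, and all masses are at most $\log^2L$. For polynomially bounded variables, such events can be discarded in expectations.

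\subsection{Oscillation of the potential}

\begin{proposition}\label{osc}
The potential of an admissible measure satisfies
\begin{equation}\label{H}
 \sup_{x,y}\frac{|u(x)-u(y)|}{(1+|x-y|)^\gamma}\prec1 .
\end{equation}
In particular $\max_i\sup_{x\in C_i}|x-y_i|\prec1$.
\end{proposition}

\begin{proof}
\step1{Reduction} Call a \emph{modification} of $\nu$ any measure obtained by adding or removing at most eight atoms of mass at most $\log^2L$. We integrate \eqref{derivs} in the mass of each atom and use Lemma~\ref{green} and $|u-\rho*u|\le1$. This shows that the potentials $u'$ of the modifications satisfy
\begin{equation}\label{modif}
 \sup_{u'}\|u'-u\|_\infty\prec1 .
\end{equation}
So it suffices to treat a standard measure $\nu$.

Suppose that $1\le\ell\les L$ and that, with overwhelming probability, all the cells of all modifications lie within distance $\ell$ of their sites. This is true when $\ell$ is a large multiple of $L$. For $|h|\le\ell$ let $X=X(\nu)=\rho*u(h)-\rho*u(0)$. We shall prove that
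\begin{equation}\label{goal}
 \EE X^q\prec\ell^{2\gamma}\,\EE(1+|X|)^{q-2}\qquad\text{for every even }q\ge2.
\end{equation}
This gives $|X|\prec\ell^\gamma$. By translation invariance and a union bound, $|u(x)-u(y)|\prec\ell^\gamma$ uniformly over $|x-y|\le\ell$. For $x\in C_i$ we have $|x-y_i|^p=u(x)-u(y_i)$. By \eqref{modif}, the hypothesis therefore holds with $L^\eps\ell^{\gamma/p}$ in place of $\ell$. Since $\gamma<p$, finitely many repetitions give it for every $\ell\ge L^\eps$, with $\eps>0$ arbitrary. This proves \eqref{H}.

\step2{Integration by parts} Write $\Phi(\nu)=\rho*u(0)$. Number the objects, and let $\nu^k$ be obtained by translating the first $k$ of them by $-h$. Each $\nu^k$ has the law of $\nu$, and $X=\sum_k(\Phi(\nu^k)-\Phi(\nu^{k-1}))$.

Fix $k$ and condition on everything except the position $z$ of the $k$-th object. Let $X_k$ be the value of $X$ when this object is removed. Regard $f=X(\nu)-X_k$ and $g=\Phi(\nu^{k-1})$ as functions of $z$. The conditional expectation of $X^{q-1}(\Phi(\nu^k)-\Phi(\nu^{k-1}))$ equals
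\[
 \fint_\T(X_k+f(z))^{q-1}\big(g(z-h)-g(z)\big)\,dz .
\]
For a function $\phi$ on $\T$ let $[\phi]_r^2=\fint_{B_r}\fint_\T|\phi(z+e)-\phi(z)|^2\,dz\,de$. This is comparable to $\sum_\xi\min(1,r|\xi|)^2|\hat\phi(\xi)|^2$. Grouping the frequencies dyadically and using $|h|\le\ell$,
\[
 \Big|\fint_\T\phi\,\big(g(\cdot-h)-g\big)\Big|\les\sum_r\frac\ell r\,[\phi]_r[g]_r,
\]
where $r$ runs over $\ell,2\ell,4\ell,\dots$ up to order $L$. By \eqref{modif}, $\|f\|_\infty\prec1$. Hence $[(X_k+f)^{q-1}]_r\prec\Psi[f]_r$, with $\Psi=(1+|X_k|)^{q-2}$.

Let $\mathcal T$ be the set of objects that have index at least $k$ and are of the same kind as the $k$-th one. Put $N=\#\mathcal T$. We claim that
\begin{equation}\label{claim}
 \EE\big[\Psi\,([f]_r^2+[g]_r^2)\big]\prec\frac{r^{2\gamma}}N\,\EE(1+|X|)^{q-2}.
\end{equation}
As $k$ varies, $N$ takes each value at most twice. Since $2\gamma\le1$, the sums over $k$ and $r$ cost only logarithms, and \eqref{goal} follows from \eqref{claim}. We prove \eqref{claim} for $g$. Up to a constant, $f$ is the difference of two functions of the same form, with $\nu$ in place of $\nu^{k-1}$ and base points $h$ and $0$. The same proof applies to each of them.

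\step3{Transfer of mass} Put $\bar r=\max(r,(V/N)^{1/d})$, so that $[g]_r\les[g]_{\bar r}$. Let $a$ be the mass of the $k$-th object. To compare $g(z)$ with $g(z')$, we place two objects of this kind at $z$ and $z'$, with masses $a-s$ and $s$, and let $s$ run from $0$ to $a$. Let $w=\cG\rho$ be computed for the intermediate measure. Let $\delta w$ be the difference of its values at the sites $z'$ and $z$; for a pair, add the difference at $z'+\theta$ and $z+\theta$. By \eqref{derivs}, $|g(z')-g(z)|\les\int_0^a|\delta w|\,ds$. By Lemma~\ref{green}, the range $\min(s,a-s)\le L^{-K}$ is negligible for large $K$. On the remaining range Cauchy--Schwarz gives
\[
 |g(z')-g(z)|^2\prec L^{-K/2}+\int_0^a\min(s,a-s)\,|\delta w|^2\,ds .
\]
Under $e^{-a}\,da\,ds$, the masses $a-s$ and $s$ are independent exponential variables. The conditional density of $z'$ given $z$ is $O(\bar r^{-d})$. We may therefore pass to the measure $\nu^+$ which has one more independent object of this kind. Let $\mathcal T^+$ be $\mathcal T$ together with this object. By \eqref{modif}, $\Psi\prec\Psi^+:=(1+|X(\nu^+)|)^{q-2}$. Here $X(\nu^+)$ is computed without translating any object, while $w$ is computed after translating the first $k-1$ objects. Both are symmetric in the $N+1$ objects of $\mathcal T^+$. By exchangeability, up to a negligible term,
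\[
 \EE\big[\Psi[g]_{\bar r}^2\big]\prec\frac{V}{\bar r^dN^2}\,\EE\Big[\Psi^+\sum_{\dist(y_i,y_j)\le\bar r}\min(m_i,m_j)\,|w_i-w_j|^2\Big],
\]
where $i,j$ run over the sites of the objects in $\mathcal T^+$. We have $N\bar r^d/V\ge1$. So the number of such sites in a ball of radius $C\bar r$ is $\prec N\bar r^d/V$, uniformly in the ball. Consequently
\[
 \EE\big[\Psi[g]_{\bar r}^2\big]\prec\frac1N\,\EE[\Psi^+\Sigma],\qquad\Sigma=\sum_im_i\sup_{B_{\bar r}(y_i)}|w_i-\rho_{\bar r}*w|^2 .
\]
By \eqref{modif}, $\EE\Psi^+\prec\EE(1+|X|)^{q-2}$. It remains to show that $\Sigma\prec r^{2\gamma}$.

\step4{Bound on $\Sigma$} Let $\Sigma'$ be defined like $\Sigma$, with $r$ in place of $\bar r$. Since $C_i\subset\overline{B_r(y_i)}$, \eqref{besov} gives
\[
 \Sigma'\les\int_\T\fint_{B_{3r}}|w(x+e)-w(x)|^2\,de\,dx\prec r^{2\gamma}.
\]
Suppose that $\bar r>r$. Summing the Poincar\'e inequality over dyadic radii and using $d\ge3$,
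\[
 \sup_{B_{\bar r}(y_i)}|\rho_r*w(y_i)-\rho_{\bar r}*w|\les\big\|\rho*|Dw|\big\|_{L^2(B_{C\bar r}(y_i))}.
\]
In this case $N\bar r^d=V$, so the overlap of these balls is $\prec1$. By \eqref{P} and Lemma~\ref{green}, $\Sigma\prec\Sigma'+\cE(w)\prec r^{2\gamma}$.
\end{proof}

\subsection{Localization}

Let $\cP=\sum_ia_i\delta_{y_i}$ be the Poisson process of unit intensity on $\R^d$ with standard exponential masses. On $\R^d$ we define $\sr$ without the restriction $r\le L^{1/4}$.

\begin{proposition}\label{local}
The following holds uniformly over admissible measures.
\begin{enumerate}
\item[(i)] As $L\to\infty$, $\EE F(\mu)/V$ converges to a constant $\sfc=\sfc(p,d)>0$.
\item[(ii)] For every $K$ and $t\ge1$, $\PP(\sup_{B_1}\sr>t)\les t^{-K}$.
\item[(iii)] One can couple $\mu$ with $\cP$ so that they agree on any given ball with probability tending to one, and $u-u(0)\to u_\infty$ locally uniformly in probability. The limit $u_\infty$ is a function of $\cP$. Modulo constants, it is equivariant under translations and under the symmetries of the cube. It is given by strict weights, with $m_i=a_i$, and it satisfies (ii).
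\end{enumerate}
\end{proposition}

\begin{proof}
Below, $\eps$ is small and $\beta=\beta(p,d)>0$ may decrease from line to line.

\step1{Gluing} Let $r\le L^{1/(4d)}$. Pack $\T$ with a grid of cubes $Q$ of side $r$ which covers all but a fraction $O(r/L)$ of the volume. An object has at most one site in a given cube. So the restriction of $\nu$ to $Q$ is within total variation distance $O(L^{-3/4})$ of that of $\cP$. Let $F_Q$, $u_Q$, $T_Q$ and $S_Q$ be the cost, potential, map and total mass of this restriction, with periodic boundary conditions on $Q$. Let $c(r)$ be the value of $r^{-d}\EE F_Q$ for $\cP$.

For a competitor $\phi$, let $\phi^\circ$ be its truncation between $\pm\frac12\dist(\cdot,Q^c)^p$. Truncations of this kind glue to a competitor on $\T$, and each of them is also a competitor for the periodic problem on its cube. If $|\phi|\le r^{\gamma+\eps}$ on $Q$, then $\phi^\circ=\phi$ outside a boundary layer of width $r^{1-\beta}$, because $\gamma<p$.

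Call $Q$ good if $|S_Q-r^d|\le r^{d-1}$ and the supremum in \eqref{H} for $u_Q$ is at most $r^\eps$. By Proposition~\ref{osc} in size $r$, a cube is bad with probability $O(r^{-K}+L^{-3/4})$. Let $\tilde u=u_Q^\circ$ on the good cubes and $\tilde u=0$ elsewhere. On a good cube $|x-T_Qx|\le r^{C\eps}$, so
\[
 \frac{S_Q}{r^d}\int_Q\tilde u\,dx-\int_Q\tilde u\,d\nu=\frac{S_Q}{r^d}\int_Q\big(\tilde u(x)-\tilde u(T_Qx)\big)\,dx\ge F_Q-Cr^{d-\beta}.
\]
Replacing $S_Q/r^d$ by $S/V$ changes the left-hand side by $O(r^{d-1+\gamma+\eps})$. The two extra atoms of $\mu$ change $F$ and $\langle\tilde u\rangle$ by an amount $\prec L^p$. Therefore
\begin{equation}\label{lower}
 \EE F(\mu)\ge\EE\langle\tilde u\rangle_\mu\ge V\big(c(r)-Cr^{-\beta}\big).
\end{equation}

Conversely, let $r\ge L^{1/(8d)}$. By Proposition~\ref{osc}, with overwhelming probability the potential $u$ of $\nu$ oscillates by at most $r^{\gamma+\eps}$ on each cube, and $|x-Tx|\le r^\eps$. Glue the functions $(u-u(z_Q))^\circ$, where $z_Q$ is the center of $Q$. The same computation shows that the result $\phi$ satisfies
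\[
 F(\nu)-CVr^{-\beta}\le\langle\phi\rangle_\nu\le\sum_QF_Q+CVr^{-\beta}
\]
in expectation. Hence $|\EE F(\mu)/V-c(r)|\les r^{-\beta}$ for $L^{1/(8d)}\le r\le L^{1/(4d)}$. In particular $|c(r)-c(r')|\les r^{-\beta}$ for $r\le r'\le r^2$. So $c(r)=\sfc+O(r^{-\beta})$ for some $\sfc$. This constant is positive because $|x-Tx|$ is at least the distance from $x$ to the nearest site. This proves (i).

By \eqref{lower} we also obtain $\EE[F(\mu)-\langle\tilde u\rangle_\mu]\les Vr^{-\beta}$, now for \emph{every} $r\le L^{1/(4d)}$. Shift the packing by an independent uniform vector. Lemma~\ref{stability} and translation invariance give
\begin{equation}\label{approx}
 \EE\big|u(h)-u(0)-(\tilde u(h)-\tilde u(0))\big|\les(1+|h|)\,r^{-\beta}.
\end{equation}

\step2{Tails} We claim that, for all $\eps'>0$ and $K$,
\begin{equation}\label{osctail}
 \PP\big(\osc_{B_t}u>t^{\gamma+\eps'}\big)\les t^{-K}\qquad(t\ge1).
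\end{equation}
Take $r=t^{K'}$ with $K'$ large. If $r>L^{1/(4d)}$, the claim follows from \eqref{H}. Otherwise, except with probability $O(r^{-\beta})$, the ball $B_{2t}$ lies in one cube and avoids its boundary layer. Then $\osc_{B_{2t}}\tilde u\les r^\eps t^\gamma$. Choose $\eps<\eps'/(2K')$, which does not affect $\beta$. Now apply \eqref{approx} and Markov's inequality to the integer points $h\in B_{2t}$. This proves \eqref{osctail}.

Suppose that (a) fails for the integer $r$ at some $z\in B_1$. Then there is a point $x\in C_i$ with $t=|x-y_i|\ge r$ and $|y_i|\le3t^3$, and $u(x)-u(y_i)=t^p$. By \eqref{osctail} and a union bound over dyadic scales and positions, this has probability $O(r^{-K})$. For $r\le L^{1/4}$ the same bound holds for (b), by binomial tail estimates. This proves (ii).

\step3{The limit} Average $\tilde u(h)-\tilde u(0)$ over the shift of the packing. Up to an error that vanishes as $L\to\infty$, the result is a function $\Psi_r(h)$ of the restriction of $\mu$ to a fixed ball. This function does not depend on $L$ and has the stated equivariance. Locally, $\mu$ converges to $\cP$ in total variation. By \eqref{approx}, the $\Psi_r(h)$ evaluated on $\cP$ are Cauchy in $L^1$ as $r\to\infty$. Their limit $u_\infty(h)$ is also the limit of $u(h)-u(0)$. The convergence is locally uniform because all these functions are competitors. By (ii), the cells meeting a given ball stay bounded in probability. Hence $u_\infty=\min_i(u_\infty(y_i)+h_i)$, and the volumes of the cells converge. Finally \eqref{osctail} passes to the limit, and (ii) follows from it as before.
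\end{proof}

\begin{proof}[Proof of Theorem~\ref{edges}]
By Lemma~\ref{xu} and translation invariance, $\dist(X_n,Y_{\pi(n)})$ has the law of $|T(0)|$ in the rescaled torus. Since $|T(0)|\les\sr(0)$, the claim follows from Proposition~\ref{local}(ii).
\end{proof}

\subsection{Homogenization}

Let $Q$ be the centered cube of side $\ell$. For $\zeta\in\R^d$ we write $\zeta\cdot y$ for the family $(\zeta\cdot y_i)$, and set
\[
 A_\ell(\zeta)=\min_\chi\int_Q\se(\zeta\cdot y+\chi).
\]
The minimum is over the $\chi$ that are supported on cells at distance more than $1$ from $Q^c$. By \eqref{U}, $A_\ell(\zeta)\les|\zeta|^2\int_Q\sr^C$. For the limiting network, symmetry gives $\EE A_\ell(\zeta)=\sigma_\ell|Q||\zeta|^2$ for some $\sigma_\ell$. We define
\[
 \sigma=\inf_{\ell\ge1}\sigma_\ell,\qquad\kappa=1/\sigma,\qquad K_0=\kappa\,G_\Lambda .
\]
We have $\sigma>0$. Indeed, $\int_Q\rho*D\chi=0$, and $\EE\,\rho*D(\zeta\cdot y)=\zeta$ by stationarity. So \eqref{P} gives $|\zeta||Q|\les(|Q|\,\EE A_\ell(\zeta))^{1/2}$.

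\begin{proposition}\label{homog}
Let $f_0\in C_c^\infty(\R^d)$ and let $f$ be the periodization of $R^{-1}f_0(\cdot/R)$. As $R\to\infty$ with $R\les L$,
\[
 \EE\fint_{B_{5R}}|\cG f-K_0*f|=o(R).
\]
\end{proposition}

\begin{proof}
We argue along an arbitrary sequence of admissible measures, and pass to subsequences freely. Let $w=\cG f$, $\phi=G_\Lambda*f$ and $\psi=(1+\dist(\cdot,0)/R)^{1-d}$. Then $|\nabla\phi|+R|\nabla^2\phi|\les\psi$, and $I:=\int_\T\psi^2$ is of order $R^d$. By \eqref{anchored} and the maximal inequality, $\EE\cE(w)\les I$. We may assume that $\EE\cE(w)/I\to E$ and $\int_\T|\nabla\phi|^2/I\to B$.

\step1{The limit seen from a typical point} Let $Z$ be independent of $\mu$, with density $\psi^2/I$. Consider the network translated by $-Z$, the function $w'=w(Z+\cdot)/\psi(Z)$ modulo constants, and $b=\nabla\phi(Z)/\psi(Z)$. We have $\EE\,\se(w')(0)=\EE\cE(w)/I$. By \eqref{P}, $\rho*|Dw'|(0)$ is bounded in $L^{3/2}(\PP)$, and the differences $w'_i-w'_j$ are tight. By Proposition~\ref{local}(iii) and Lemma~\ref{hessian}, there is a joint limit in law $(\cP,w',b)$, and it satisfies $\EE\,\se(w')(0)\le E$ and $\EE|b|^2=B$. Since $\psi$ and $\nabla\phi$ vary on the scale $R$, the limit is stationary and $b$ is invariant.

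By the ergodic theorem, $\rho_t*Dw'(0)$ converges in $L^1$, as $t\to\infty$, to an invariant vector $\zeta$. It is independent of $\cP$, because $\cP$ is ergodic. With the Poincar\'e inequality we also obtain constants $c=c(\ell)$, possibly random, such that
\begin{equation}\label{sublinear}
 \EE\,\frac1\ell\fint_Q|w'-\zeta\cdot x-c|\,dx\longrightarrow0\qquad(\ell\to\infty).
\end{equation}
On the torus, $\cE(w)=\int_\T\nabla\phi\cdot Dw$. For fixed $t$, replacing $Dw$ by $\rho_t*Dw$ changes this by $O(tI/R)$ in expectation. Hence $E=\EE[b\cdot\rho_t*Dw'(0)]$ for every $t$, and so $E=\EE[b\cdot\zeta]$.

\step2{Lower bound on the energy} We show that $\EE\,\se(w')(0)\ge\sigma\EE|\zeta|^2$. We may restrict all expectations to an invariant event on which $\zeta$ is bounded. Fix $\delta>0$. Let $\eta$ be a cut-off equal to $1$ on $(1-2\delta)Q$ and to $0$ outside $(1-\delta)Q$, with $|\nabla\eta|\les1/(\delta\ell)$. Let $\chi_i$ be $\eta(y_i)$ times the truncation of $w'_i-\zeta\cdot y_i-c$ at $\pm\delta^2\ell$. With probability tending to one as $\ell\to\infty$, $\chi$ is allowed in the definition of $A_\ell$. Otherwise we replace it by $0$. Across $\Gamma_{ij}$, the increment of $\zeta\cdot y+\chi$ has the form
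\[
 \vartheta_{ij}(w'_i-w'_j)+(1-\vartheta_{ij})\,\zeta\cdot(y_i-y_j)+O(\delta|y_i-y_j|),\qquad\vartheta_{ij}\in[0,1].
\]
Consider the set of $z\in Q$ such that $\vartheta_{ij}\ne1$ for some $\Gamma_{ij}$ meeting $B_1(z)$. The oscillation of $w'-\zeta\cdot y$ over the cells meeting $B_1(z)$ is finite and stationary. So by \eqref{sublinear}, this set has expected volume $(O(\delta)+o(1))|Q|$. By convexity and \eqref{U},
\[
 \sigma\,\EE|\zeta|^2\le\EE A_\ell(\zeta)/|Q|\le(1+\delta)\,\EE\,\se(w')(0)+C\delta^{1/2}+o(1).
\]
Letting $\ell\to\infty$ and then $\delta\to0$ proves the claim. Together with Step 1 it gives $E\le(BE/\sigma)^{1/2}$, that is, $E\le\kappa B$.

\step3{Conclusion} Fix $\ell$. By Proposition~\ref{local}(iii), a minimizer for the limiting network is allowed on the torus with probability tending to one. With Lemma~\ref{hessian} and uniform integrability, this gives $\limsup\EE A_\ell(\zeta)\le\sigma_\ell|Q||\zeta|^2$ on the torus.

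Pack $\T$ with randomly shifted cubes of side $\ell$. On the cube with center $z_Q$, let $\chi_Q$ be a minimizer for $\zeta=\nabla\phi(z_Q)$. Put $\tilde w_i=\phi(y_i)+\sum_Q\chi_{Q,i}$. By \eqref{U} and \eqref{P},
\[
 \limsup\EE\cE(\tilde w)/I\le\sigma_\ell B,\qquad \EE\int_{B_1(x)}|\tilde w-\phi|\les_\ell\psi(x).
\]
The second bound gives $\EE\,\cE(w,\tilde w)/I=\EE\int_\T(f-\fint_\T f)\tilde w/I\to B$. Expanding the square,
\[
 \limsup\EE\,\cE(w-\kappa\tilde w)/I\le\kappa B-2\kappa B+\kappa^2\sigma_\ell B=\kappa^2(\sigma_\ell-\sigma)B .
\]
The right-hand side can be made arbitrarily small, and \eqref{anchored} concludes the proof.
\end{proof}

\subsection{Asymptotics of the Green function}

Fix $\tau\in(0,1)$. For $1\le R\les L$, let
\[
 \Delta_R=R^{d-2}\max\big\{|G(i,j)-K_0(y_i-y_j)|\ :\ y_i,y_j\in B_R,\ \dist(y_i,y_j)\ge\tau R\big\}.
\]
Let $E_R$ be the event that $\sr\le R^{\eps_0/2}$ on $B_{10R}$. We take $E_R$ empty when $R$ is less than a large constant depending on $\tau$. By Proposition~\ref{local}(ii), $\PP(E_R^c)\les R^{-K}$ for every $K$.

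\begin{proposition}\label{coulomb}
For every $q<\infty$, $\|\Delta_R1_{E_R}\|_{L^q(\PP)}$ is bounded, and it tends to zero as $R\to\infty$, uniformly in $L$.
\end{proposition}

\begin{proof}
We work on $E_R$. We write $\Theta$ for any quantity of the form $C\sup_{R'\ge R}(\fint_{B_{R'}}\sr^q)^C$. By Proposition~\ref{local}(ii) and the maximal inequality, it has bounded moments of all orders.

\step1{A priori bounds} Let $|f|\le1$ be supported in $B_{5R}$. Two applications of \eqref{anchored} give $\fint_{B_{5R}}|\cG f|\le\Theta R^2$. By Proposition~\ref{moser}, $|(\cG f)_j|\le\Theta R^2$ for $y_j\in B_{2R}$. By duality, $\int_{B_{5R}}|G(\cdot,j)|\le\Theta R^2$. Away from $j$ we have $\cL G(\cdot,j)=-m/V$. Proposition~\ref{moser} on balls of radius $\tau R/20$ therefore gives
\begin{equation}\label{apriori}
 |G(i,j)|\le\Theta R^{2-d}\qquad\text{for }y_i,y_j\in B_{2R},\ \dist(y_i,y_j)\ge\tau R/2 .
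\end{equation}
It remains to prove that $\Delta_R\to0$ in probability.

\step2{From averages to values} Fix $\eta\in(0,1)$ and $y_i\in B_{2R}$. Suppose that $|\cL w|\les R^{-2}m$ and $|\nabla\phi|\les1/R$ on $B_{3\eta R}(y_i)$. On a ball of radius $4\eta R$, H\"older's inequality bounds the factor $N^C$ in Proposition~\ref{moser} by $\Theta\eta^{-1/2}$, with $\Theta$ independent of $\eta$. Applying that proposition to $\pm(w-\phi(y_i))$ gives, for large $R$,
\begin{equation}\label{upgrade}
 |w_i-\phi(y_i)|\le\Theta\,\eta^{-1/2}\Big(\fint_{B_{3\eta R}(y_i)}|w-\phi|+\eta\Big).
\end{equation}
So convergence in mean implies uniform convergence, by letting $R\to\infty$ and then $\eta\to0$.

\step3{Conclusion} Fix a small $\delta$. We apply Proposition~\ref{homog} and \eqref{upgrade} to multiples of $\rho_{\delta R}(\cdot-x)$, for $x$ in a finite net of $B_{2R}$. Step 1 gives equicontinuity in $x$. Thus, in probability,
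\[
 R^{d-2}\sup_{x,y_j\in B_{2R}}\big|\rho_{\delta R}*G(\cdot,j)(x)-\rho_{\delta R}*K_0(x-y_j)\big|\longrightarrow0 .
\]
Let $i,j$ be as in the definition of $\Delta_R$. By \eqref{apriori}, $G(\cdot,j)$ agrees on $B_{\tau R/4}(y_i)$ with its truncation at $\pm\Theta R^{2-d}$. As in \eqref{trunc}, this truncation has energy at most $\Theta R^{2-d}$. By \eqref{P},
\[
 \fint_{B_{\tau R/8}(y_i)}\big|G(\cdot,j)-\rho_{\delta R}*G(\cdot,j)\big|\le\Theta\,\delta R^{2-d}.
\]
The same bound holds for $K_0(\cdot-y_j)$. As $\delta$ is arbitrary, $R^{d-2}\fint_{B_{\tau R/8}(y_i)}|G(\cdot,j)-K_0(\cdot-y_j)|$ tends to zero in probability, uniformly in $i,j$. Now apply \eqref{upgrade} with $w=R^{d-2}G(\cdot,j)$.
\end{proof}

On $E_R^c$ we use a crude bound. The cells whose sites lie in $B_R$ are contained in the ball of radius $R+C\sup_{B_R}\sr$. We apply \eqref{P} and \eqref{anchored} on this ball and argue as in Lemma~\ref{green}. For $y_i,y_j\in B_R$ we obtain
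\begin{equation}\label{crude}
 |G(i,j)|\le Z_R\,(m_im_j)^{-1/2},\qquad|(\cG\rho)_j|\le Z_R\,m_j^{-1/2},\qquad\|Z_R\|_{L^q(\PP)}\les_qR^C .
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

\step1{Comparison with a double cover} For a lattice $\Lambda$ of integer covolume $V$, let $\mathcal F(\Lambda)$ be $\EE F/V$ for $V$ single atoms. By Lemma~\ref{xu}, this equals $\EE M/V$. Let $\Lambda\subset\Lambda^\circ$ have index two, with $V$ even, and let $\theta$ generate $\Lambda^\circ/\Lambda$. We claim that
\begin{equation}\label{cover}
 \mathcal F(\Lambda^\circ)-\mathcal F(\Lambda)=\kappa\,G_\Lambda(\theta)+o(L^{2-d}).
\end{equation}
A potential on $\R^d/\Lambda^\circ$ lifts to a potential on $\T$. So $V\mathcal F(\Lambda^\circ)$ is the expected cost of $V/2$ pairs on $\T$. We replace the pairs, one at a time, by two independent single atoms. Let $\nu$ be the sum of the objects not involved in a given replacement. By \eqref{derivs}, the continuity of $F$ and Lemma~\ref{green},
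\[
 F(\nu+a\delta_z+a'\delta_{z'})-F(\nu+a\delta_z)-F(\nu+a'\delta_{z'})+F(\nu)=\int_0^a\!\!\int_0^{a'}\frac VS\,G(z,z')\,dt\,ds .
\]
Here $S$ and $G$ refer to $\nu+s\delta_z+t\delta_{z'}$. The expectations of the last three terms on the left are the same before and after the replacement. The right-hand side has expectation $\EE[aa'\frac VSG(z,z')]$ for the admissible measure in which $s/a$ and $t/a'$ are independent and uniform on $[0,1]$.

Before the replacement, $a'=a$ and $z'=z+\theta$. We use Proposition~\ref{coulomb} with $R$ a large multiple of $L$, and \eqref{crude} on $E_R^c$. Since $\EE a^2=2$, the expectation is $2K_0(\theta)+o(L^{2-d})$.

After the replacement, $z$ and $z'$ are independent, so $\EE K_0(z-z')=0$. We must show that $G-K_0$ contributes $o(L^{2-d})$. For fixed $\tau$, distances larger than $\tau L$ are treated as before. For a dyadic $R$ with $L^{1/(2d)}\le R\le\tau L$, cover $\T$ by $O((L/R)^d)$ balls and apply Proposition~\ref{coulomb} in each of them. By H\"older's inequality with a large exponent $q$, the distances of order $R$ contribute at most
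\[
 CR^{2-d}(L/R)^{d/q}(R/L)^{d(1-2/q)}\les L^{2-d}\,R/L .
\]
These bounds sum to $O(\tau L^{2-d})$. By Lemma~\ref{green}, the distances below $L^{1/(2d)}$ contribute an amount $\prec L^{1/2-d}$. Summing over the $V/2$ replacements gives \eqref{cover}.

\step2{Proof of (i)} We have $G_{\Lambda^\circ}=G_\Lambda+G_\Lambda(\cdot+\theta)$, and so $G_\Lambda(\theta)=\sR(\Lambda^\circ)-\sR(\Lambda)$. Let $\Lambda_0$ be the rescaled lattice of the theorem, of covolume $n=L^d$. Choose sublattices $\Lambda_0\supset\Lambda_1\supset\cdots$, each of index two in the previous one, with $\Lambda_{k+d}=2\Lambda_k$. Since $d\ge3$, the errors in \eqref{cover} along this chain sum to $o(L^{2-d})$. Moreover $\sR(\Lambda_k)\to0$, and $\mathcal F(\Lambda_k)\to\sfc$ by Proposition~\ref{local}(i). Therefore
\[
 \EE M=n\big(\sfc+\kappa\,\sR(\Lambda_0)+o(L^{2-d})\big).
\]
Since $\sR$ is homogeneous of degree $2-d$ and $M=L^pM_n$, this is (i).

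\step3{Linear response} From now on $d\in\{3,4\}$, $V=n$ and $\mu=\sum_{j\le n}a_j\delta_{Y_j}$. Put $K=\rho*K_0$ and $\cI=\int_\T K^2$. By Parseval's identity, in terms of the lattice $\Lambda$ of unit covolume in the theorem,
\begin{equation}\label{I}
 \cI\sim\frac{\kappa^2L}{16\pi^4}\sum_{k\in\Lambda^*\setminus\{0\}}|k|^{-4}\quad(d=3),\qquad\cI\sim\frac{\kappa^2\log L}{8\pi^2}\quad(d=4).
\end{equation}
In both cases $\cI$ tends to infinity and is comparable to the sum of $R^{4-d}$ over dyadic $R\les L$. We claim that
\begin{align}
 \EE\fint_\T\Big|u+\sum_ja_jK(\cdot-Y_j)\Big|^2&=o(\cI),\label{lin1}\\
 (n-1)\,\EE\big[F(\mu)\,K(Y_1-Y_2)\big]&=\cI+o(\cI).\label{lin2}
\end{align}

For \eqref{lin1} it suffices to bound the variance of the centered variable $W=\rho*u(0)+\sum_ja_jK(Y_j)$. We use the Efron--Stein inequality, comparing $W$ with its value at $a_j=0$. For an exponential variable $a$, Cauchy--Schwarz gives $\EE(\int_0^ag)^2\les\EE[(a^{1/2}+a)\,g(a)^2]$. With \eqref{derivs} we get
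\[
 \Var W\les\EE\sum_j(a_j^{1/2}+a_j)\Big|\frac VS(\cG\rho)_j-K(Y_j)\Big|^2 .
\]
Split the sum into dyadic shells, according to the order $R$ of $1+\dist(Y_j,0)$. On $E_{CR}$, the number $(\cG\rho)_j$ is an average of $G(i,j)$ over sites within distance $R^{\eps_0}$ of the origin, so Proposition~\ref{coulomb} applies. On $E_{CR}^c$ we use \eqref{crude} and the fact that $a_j^{-1/2}\in L^{3/2}(\PP)$. The shell contributes at most $\eps(R)R^{4-d}$, where $\eps(R)$ is bounded and tends to zero as $R\to\infty$, uniformly in $L$. This proves \eqref{lin1}.

For \eqref{lin2}, use $\EE[g(a)-g(0)]=\EE g'(a)$ in $a_1$ and in $a_2$. The terms with $a_1=0$ or $a_2=0$ vanish, because $K$ has zero mean. By \eqref{derivs} and stationarity, the left-hand side of \eqref{lin2} equals
\[
 \EE\sum_{Y_i\in[0,1)^d}\ \sum_{j\ne i}\frac VS\,G(i,j)\,K(Y_i-Y_j).
\]
The same decomposition into shells allows us to replace $\frac VSG(i,j)$ by $K(Y_i-Y_j)$, with an error $o(\cI)$. This gives \eqref{lin2}.

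\step4{The Coulomb energy} Let
\[
 \mathcal Q=\sum_{i<j}K(X_i-X_j)+\sum_{i<j}K(Y_i-Y_j)-\sum_{i,j}K(X_i-Y_j),
\]
so that $\EE\mathcal Q=0$ and $\Var\mathcal Q=(2n-1)\cI$. Put $U_X=\sum_{i<n}K(\cdot-X_i)$ and $U_Y=-\sum_jK(\cdot-Y_j)$. The variable $M-\mathcal Q$ is symmetric under the exchange of the two samples. So the Efron--Stein inequality reads
\[
 \Var(M-\mathcal Q)\le2n\,\EE\fint_\T|U-U_X-U_Y|^2 .
\]
We expand the square. First, $\EE\fint(U_X+U_Y)^2\sim2\cI$. By Lemma~\ref{xu} and \eqref{lin1}, $\EE\fint U^2\sim2\cI$ and $\EE\fint UU_Y\sim\cI$. For the last term we exchange the two samples and use Lemma~\ref{xu} and \eqref{lin2}:
\[
 \EE\fint_\T UU_X=(n-1)\,\EE[M\,K(X_1-X_n)]=(n-1)\,\EE[F(\mu)K(Y_1-Y_2)]\sim\cI .
\]
The terms cancel, and we conclude that
\begin{equation}\label{final}
 \Var(M-\mathcal Q)=o(n\cI).
\end{equation}
In particular $\Var M\sim2n\cI$. With \eqref{I} and $M=L^pM_n$, this gives the variances in (ii) and (iii).

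\step5{Limit laws} By \eqref{final}, it remains to find the limit law of $\mathcal Q$. For $k\in\Lambda^*\setminus\{0\}$ let $\xi_k=(2n)^{-1/2}\sum_j(e^{2\pi ik\cdot X_j/L}-e^{2\pi ik\cdot Y_j/L})$, and let $\hat\rho(k)=\int\rho(x)e^{-2\pi ik\cdot x}dx$. Then
\[
 \mathcal Q=\kappa L^2\sum_{k\in\Lambda^*\setminus\{0\}}\hat\rho(k/L)\,\frac{|\xi_k|^2-1}{4\pi^2|k|^2}.
\]
If $d=3$, the modes with $|k|>A$ contribute $O(L^4/A)$ to the variance. The finitely many remaining $\xi_k$ converge jointly to standard complex Gaussian variables, which are independent apart from the relation $\xi_{-k}=\overline{\xi_k}$. This proves (ii).

If $d=4$, we use Hall's theorem \cite[Theorem 1]{Ha}. Let $Z_i$ be i.i.d., and let $H=H_n$ be a symmetric kernel with $\EE[H(Z_1,Z_2)\mid Z_1]=0$. Put $H^{(2)}(z,z')=\EE[H(Z_1,z)H(Z_1,z')]$. The theorem states that $\sum_{i<j}H(Z_i,Z_j)$, divided by its standard deviation, is asymptotically standard Gaussian provided that
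\[
 \EE H^{(2)}(Z_1,Z_2)^2+n^{-1}\EE H(Z_1,Z_2)^4=o\big((\EE H(Z_1,Z_2)^2)^2\big).
\]
Take $Z_i=(X_i,Y_i)$. Then $\mathcal Q$ is such a sum, apart from the terms $-K(X_i-Y_i)$, whose total variance $\cI$ is negligible. We have $\EE H^2=4\cI/n$. Moreover $\EE H^4\les n^{-1}\int_\T K^4\les n^{-1}$ and $\EE(H^{(2)})^2\les L^{-8}\sum_{k\ne0}|k|^{-8}\les n^{-2}$. Since $\cI\to\infty$, the condition holds. This proves (iii). \qed

\end{document}
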